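\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
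\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Averages over forms in quasi-polynomially many variables]
{Averages of arithmetic functions over forms in quasi-polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Destagnol and Sofos evaluated the average of an arithmetic function over the
values of a smooth form of degree $d$ in more than $2^d(d-1)$ variables, using
only its distribution in residue classes to fixed moduli. We show that
$d^{(6+o(1))\log d/\log\log d}$ variables suffice, as long as the function does
not exceed its mean modulus by a fixed power of the range of summation. In
particular, the conjectures of Bateman--Horn and Chowla hold for every smooth
form in that many variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
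\tableofcontents

\section{Introduction}

Let $f$ be an integer form of degree $d$ in $n$ variables. How often $f$ is
prime, and whether the M\"obius function cancels along its values, are both
questions about the sum of an arithmetic function $k$ over the numbers $f(x)$.
Two features of $k$ are expected to decide the answer: its mean size
$\omega(y)$ near $y$, and the share $\rho(a,q)$ of its mass in the class $a$
modulo $q$. Weighting each class by the frequency with which $f$ falls in it
gives the prediction
\[
\sum_{x\in\Z^n\cap P\cB}k(f(x))\approx
\int_{P\cB}\omega(f(x))\dd x\sum_{x\in(\Z/q\Z)^n}\frac{\rho(f(x),q)}{q^{n-1}}
\]
for a box $\cB$ and a highly divisible modulus $q$.

Destagnol and Sofos \cite[Theorem 1.1]{DS} confirmed this for smooth $f$ with
$n>2^d(d-1)$, and with Lyczak \cite{DLS} they extended it to systems. The
condition on $n$ is inherited from Birch \cite{Birch}. For primes and
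square-free numbers it can be halved \cite{DS19}. For the equation $f=0$,
Birch's condition was relaxed by Browning and Prendiville \cite{BP}, and
recently to $n\geq2^{d+1}-3$ by Diao and Wurzinger \cite{DW}. All these
conditions are exponential in $d$. Over $\mathbb F_q(t)$, with $q$ large and
the characteristic greater than $d$, Hase-Liu \cite{HL} needs only quadratically
many variables.

We shall establish the prediction over $\Z$, for every smooth form, with
$d^{o(\log d)}$ variables.

\subsection{The general result}
Let $k:\N\to\CC$ be any function and let $\omega:[1,\infty)\to\CC$ be continuous.
For $q\in\N$ and $a\in\Z/q\Z$ let $\rho(a,q)\in\CC$. As in \cite{DS}, put
\[
E(x,q):=\sup_{1\leq y\leq x}\ \max_{a\in\Z/q\Z}
\Bigg|\sum_{\substack{1\leq m\leq y\\ m\equiv a\bmod q}}k(m)
-\rho(a,q)\int_1^y\omega(t)\dd t\Bigg|.
\]
A form $f$ is \emph{smooth} if $\nabla f$ has no non-zero complex zero.

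\begin{definition}
Throughout, $\cB\subset[-1,1]^n$ is a product of closed intervals of positive
length and $b:=2\max_{\cB}|f|$. We write
\begin{gather*}
\|k\|_1:=\sum_{m\leq bP^d}|k(m)|,\qquad
\|k\|_\infty:=\max_{m\leq bP^d}|k(m)|,\qquad
\widetilde\eps(q):=\sum_{r\in\N,\ r\nmid q}r^{-2},\\
\Omega(P):=\int\limits_{\substack{x\in\cB\\ f(x)>P^{-d}}}\omega(P^df(x))\dd x,
\qquad
\sigma(q):=q^{1-n}\sum_{x\in(\Z/q\Z)^n}\rho(f(x),q).
\end{gather*}
\end{definition}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $d_0$ with the following property. Let
$f\in\Z[x_1,\ldots,x_n]$ be a smooth form of degree $d\geq d_0$ with
\begin{equation}\label{eq:n}
n\geq d^{(6+\eps)\log d/\log\log d}.
\end{equation}
Then there is $\delta=\delta(f)>0$ such that for all large $P$ and all
$k,\omega,\rho,q$ we have
\[
\frac1{P^n}\sum_{\substack{x\in\Z^n\cap P\cB\\ f(x)>0}}k(f(x))
=\Omega(P)\sigma(q)
+O\left(\frac{\|k\|_\infty}{P^{\delta}}
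+\frac{\widetilde\eps(q)\|k\|_1}{P^d}+\frac{qE(bP^d,q)}{P^d}\right).
\]
The implied constant depends only on $f$ and $\cB$.
\end{theorem}

Negative values are covered by passing from $f$ to $-f$.

\begin{remark}
For the moduli $q$ used in \cite{DS}, the main term is the same as theirs and
the last two error terms are no larger. The price of \eqref{eq:n} is the first
error term, which there reads $\|k\|_1P^{-d-\delta}$. This is harmless for
primes, divisor functions and the like. It excludes very sparse sets such as
the squares, which \cite{DS} does treat. The stronger error term would imply
that each single equation $f(x)=m$ with $m\geq1$ has $O(P^{n-d})$ solutions in
$P\cB$, and we do not prove this.
\end{remark}

\begin{remark}
We expect a linear function of $d$ to suffice in \eqref{eq:n}, but we have not
reached a polynomial bound. The improvement is an asymptotic one: $d_0$ is very
large, and we compute neither $d_0$ nor $\delta$.
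\end{remark}

\subsection{A version without error terms}
In applications it is enough to understand $k$ to each fixed modulus.

\begin{theorem}\label{thm:limit}
Let $f$ be as in Theorem~\ref{thm:main}. Assume that $\Omega(P)\neq0$ for large
$P$ and that
\begin{itemize}
\item $\|k\|_\infty\ll_\eta P^\eta|\Omega(P)|$ for every $\eta>0$;
\item $\|k\|_1\ll P^d|\Omega(P)|$;
\item $E(bP^d,q)=o(P^d|\Omega(P)|)$ for every fixed $q$.
\end{itemize}
Then the following limits exist and are equal:
\[
\lim_{P\to\infty}\frac1{P^n\Omega(P)}
\sum_{\substack{x\in\Z^n\cap P\cB\\ f(x)>0}}k(f(x))
=\lim_{z\to\infty}\sigma(z!).
\]
\end{theorem}

\subsection{The Hardy--Littlewood formula for almost all integers}
Both theorems come from a statement in which $k$ does not appear. Write
$\ee(z)=\exp(2\pi iz)$ and
\begin{gather*}
r_P(m):=\#\{x\in\Z^n\cap P\cB:f(x)=m\},\\
S_{a,q}:=\sum_{x\in(\Z/q\Z)^n}\ee(af(x)/q),\qquad
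\fS(m):=\sum_{q=1}^\infty q^{-n}\sum_{a\in(\Z/q\Z)^*}S_{a,q}\,\ee(-am/q).
\end{gather*}
Let $\fJ$ be the right-continuous density of the image under $f$ of Lebesgue
measure on $\cB$. Lemma~\ref{lem:local} shows that $\fS$ and $\fJ$ exist and
are bounded.

\begin{theorem}\label{thm:L1}
Let $f$ be as in Theorem~\ref{thm:main}. There is $\delta=\delta(f)>0$ such that
\[
\sum_{m\in\Z}\big|r_P(m)-P^{n-d}\fS(m)\fJ(mP^{-d})\big|\ll P^{n-\delta}.
\]
\end{theorem}

In particular $f$ takes $\gg P^d$ distinct values on $\Z^n\cap P\cB$. For this
to hold, $n\geq d$ is necessary.

\subsection{Prime values}
Let $\Lambda$ be the von Mangoldt function.

\begin{theorem}\label{thm:primes}
Let $f$ be as in Theorem~\ref{thm:main}, and let $N_p$ be the number of its
zeros in $\mathbb F_p^n$. Then
\[
\lim_{P\to\infty}\frac1{P^n}\sum_{\substack{x\in\Z^n\cap P\cB\\ f(x)>0}}
\Lambda(f(x))
=\vol\{x\in\cB:f(x)>0\}\prod_p\frac{1-N_pp^{-n}}{1-p^{-1}}.
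\]
\end{theorem}

\subsection{Chowla's conjecture and coefficients of cusp forms}

\begin{theorem}\label{thm:chowla}
Let $f$ be as in Theorem~\ref{thm:main}. Let $k$ be either the M\"obius
function or the sequence of Hecke eigenvalues of a holomorphic cuspidal
eigenform for $\mathrm{SL}_2(\Z)$, normalised so that $|k(p)|\leq2$. Then
\[
\lim_{P\to\infty}\frac1{P^n}\sum_{\substack{x\in\Z^n\cap P\cB\\ f(x)\neq0}}
k(|f(x)|)=0.
\]
\end{theorem}

Theorems~\ref{thm:primes} and~\ref{thm:chowla} are proved in \S\ref{s:appl}.

\subsection{The method}
We never estimate an exponential sum of $f$ on the minor arcs. Restricting $f$
to the plane spanned by two integer vectors gives a binary form. A variance
computation shows that the minor arc part of $k$ cancels along all binary forms
outside a set of density $P^{-c}$. So it is enough to show that the restrictions
of $f$ are not concentrated on so small a set. This asks for a lower bound on
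the number of values of a system of forms, and is the subject of \S\ref{s:values}.

We call the exponent by which such a count falls short of its maximum the
deficiency. We substitute into the forms polynomials in $h$ auxiliary variables,
where $h$ is roughly $(\log d)^{1/3}$, and sort the coefficients of the result
by their order of vanishing along a fixed divisor. Adding one more auxiliary
variable costs a factor of about $d$ in $n$. In return it replaces the bound for
the deficiency at order $j$ by the average of the bounds at orders up to $j$
(Lemma~\ref{lem:average}). On its own, this process needs about $\log d$ steps
to reach bounded order. The main point is that it can be stopped at order
$d^{1-O(1/h)}$, where a second argument takes over (Lemma~\ref{lem:thin}). Then
$O(\log d/\log h)$ steps suffice.

Several steps have precedents. Cancellation of an arithmetic function along
almost all polynomials is the theme of Browning, Sofos and Ter\"av\"ainen
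\cite{BST}. Amplifying a deficiency by adding one dimension at a time is in the
spirit of Bourgain's work on $(n,k)$-Besicovitch sets \cite{Bourgain}. Comparing
a polynomial family with a degenerate member is a problem of arithmetic Kakeya
type; see \cite{GR}. Lemma~\ref{lem:thin} uses a device from
\cite{BGKL,TZS}: side information of low degree in the auxiliary variables is
cheap to record.

\section{Value sets of systems of forms}\label{s:values}

We write $|x|$ for the sup norm of a vector and $|\mu|$ for the sum of the
entries of a multi-index. Fix $d\geq2$. A \emph{system} on $\Z^N$ is a
$\Q$-vector space $V$ of rational forms of degree $d$ in $N$ variables. We write
$V(x)$ for the list of values at $x$ of a fixed basis of $V$.

\begin{definition}
A \emph{dense family} in $\Z^N$ is a collection of finite sets
$S=S_P\subset\Z^N$, indexed by an unbounded set of reals $P$, such that
\[
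\max_{x\in S}|x|\leq P^{1+o(1)}\quad\text{and}\quad \#S\geq P^{N-o(1)}
\qquad(P\to\infty).
\]
For systems $U\subset V$ put
\[
\nu(V|U;S):=\max_{x_0\in S}\#\{V(x):x\in S,\ U(x)=U(x_0)\}.
\]
The \emph{deficiency} of $V$ relative to $U$ is
\[
\Delta(V|U):=\sup_{S}\ \limsup_{P\to\infty}
\left(d\dim(V/U)-\frac{\log\nu(V|U;S)}{\log P}\right),
\]
where the supremum is over dense families. We put $\Delta(V):=\Delta(V|0)$.
\end{definition}

Each form takes at most $P^{d+o(1)}$ values on $S$, so
\begin{equation}\label{eq:trivial}
1\leq\nu(V|U;S)\leq P^{d\dim(V/U)+o(1)}.
\end{equation}
For integer forms $F=(F_1,\ldots,F_R)$ of degree $d$ in $n$ variables, define
\[
\rk F:=\min_{0\neq\lambda\in\CC^R}\operatorname{codim}
\{x\in\CC^n:\lambda_1\nabla F_1(x)+\cdots+\lambda_R\nabla F_R(x)=0\}.
\]
If $\rk F>0$, the $F_r$ are linearly independent. Angle brackets denote spans
over $\Q$. The goal of this section is the following.

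\begin{proposition}\label{prop:key}
Let $\eps>0$ and let $d$ be large in terms of $\eps$. If
$\rk F\geq R\,d^{(6+\eps)\log d/\log\log d}$, then
\[
\Delta(\spn{F_1,\ldots,F_R})\leq\frac{R}{2000d}.
\]
\end{proposition}

\subsection{Properties of the deficiency}

\begin{lemma}\label{lem:basic}
Let $U\subset V$ be systems.
\begin{enumerate}
\item[(i)] $\max\{\Delta(U),\Delta(V|U)\}\leq\Delta(V)$.
\item[(ii)] Given $\Delta'<\Delta(V)$ and finitely many systems $U_j\subset V$,
there is a dense family $S$ with
$\nu(V|U_j;S)\leq P^{d\dim(V/U_j)+\Delta(U_j)-\Delta'+o(1)}$ for all $j$.
\item[(iii)] $\Delta(V)\leq\Delta(U)+\Delta(V|U)\leq\Delta(U)+d\dim(V/U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $\#V(S)\leq\#U(S)\cdot\nu(V|U;S)$ and bound either factor by
\eqref{eq:trivial}.

For (ii), take a dense family $S_0$ with $\#V(S_0)\leq P^{d\dim V-\Delta'}$. For
$x\in S_0$ let $\nu_j(x)$ be the number of values $V(x')$ with $x'\in S_0$ and
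$U_j(x')=U_j(x)$. By dyadic pigeonholing there are a dense family $S\subset S_0$
and numbers $\nu_j$ with $\nu_j\leq\nu_j(x)<2\nu_j$ for all $x\in S$ and all
$j$. Then $\nu(V|U_j;S)\leq2\nu_j$ and $\nu_j\,\#U_j(S)\leq\#V(S_0)$. Since
$\#U_j(S)\geq P^{d\dim U_j-\Delta(U_j)-o(1)}$, this gives (ii). Part (iii)
follows from (ii) and \eqref{eq:trivial}.
\end{proof}

\begin{lemma}\label{lem:pattern}
Let $S$ be a dense family in $\Z^N$ and fix $g\in\N$. There is an integer
$L=P^{o(1)}$ with the following property. For every map
$p:\{1,\ldots,L\}\to\Z^N\cap[-P,P]^N$ there are distinct
$u_1,\ldots,u_g\in\{1,\ldots,L\}$ such that $P^{N-o(1)}$ points $x$ satisfy
$x+p(u_j)\in S$ for all $j$. The $o(1)$ is uniform in $p$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of integer points of a cube of side $P^{1+o(1)}$
containing $S+[-P,P]^N$. Put $\theta=\#S/\#\mathcal C=P^{-o(1)}$ and
$L=\lceil2g/\theta\rceil$. The number of $u$ with $x+p(u)\in S$ is at most $L$,
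and its mean over $x\in\mathcal C$ is $\theta L\geq2g$. So it is at least $g$
for a proportion at least $\theta/2$ of the $x$. Now pigeonhole over the at most
$L^g$ tuples $(u_j)$.
\end{proof}

When $p$ runs over a family of maps, the same tuple $(u_j)$ serves for a
proportion at least $L^{-g}$ of them. We use this in the next two lemmas.

\begin{lemma}\label{lem:curve}
Let $V$ be a system on $\Z^N$ and $w\in\N$. Let $V^{[w]}$ be the system on
$\Z^{(w+1)N}$ spanned by the coefficients in $s$ of $G(x_0+x_1s+\cdots+x_ws^w)$
for $G\in V$. Then $(dw+1)\Delta(V)\leq\Delta(V^{[w]})$.
\end{lemma}

\begin{proof}
Substituting $x_i=p_ix$ with scalars $p_i$ gives $G(x)p(s)^d$, where
$p(s)=\sum p_is^i$. The powers $p^d$ span the polynomials of degree at most
$dw$. Hence $\dim V^{[w]}=(dw+1)\dim V$.

Given a dense family $S$, apply Lemma~\ref{lem:pattern} with $g=dw+1$ to the
maps $u\mapsto\sum_{i\geq1}x_iu^i$ with $|x_i|\leq P/(wL^w)$. We obtain distinct
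$u_1,\ldots,u_g$ and a dense family $S'$ of tuples $(x_0,\ldots,x_w)$ with
$\sum_ix_iu_j^i\in S$ for all $j$. By interpolation,
$\#V^{[w]}(S')\leq(\#V(S))^g$.
\end{proof}

Let $\iota:\Z^{N'}\to\Z^N$ be a linear map, which we call a \emph{direction},
and let $J\in\N$. For a system $V$ on $\Z^N$, let $V^+$ be the system on
$\Z^{N+JN'}$ spanned by the coefficients in $u_1,\ldots,u_J$ of
\[
G(x+u_1\iota(y_1)+\cdots+u_J\iota(y_J)),\qquad G\in V.
\]
Let $V_{<j}$ consist of the $G\in V$ for which $G(x+u\iota(y))$ has degree less
than $j$ in $u$ for all $x,y$. In particular $V_{<0}=0$.

\begin{lemma}\label{lem:growth}
With this notation the following hold.
\begin{enumerate}
\item[(i)] If $J=1$ and $1\leq j_0\leq d$, then
$j_0\Delta(V)\leq\Delta(V^+)+\sum_{0\leq j<j_0}\Delta(V_{<j})$.
\item[(ii)] If $V_{<d-1}\subset U\subset V$, then
$\binom{d-1+J}{J}\Delta(V|U)\leq\Delta(V^+)$.
\end{enumerate}
\end{lemma}

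\begin{proof}
Let $U\subset V$ be any subsystem. The coefficient of $u^\mu$ is a non-zero
multiple of
$\partial_{\iota(y_1)}^{\mu_1}\cdots\partial_{\iota(y_J)}^{\mu_J}G(x)$. By
polarisation it vanishes identically if and only if $G\in V_{<|\mu|}$. It has
multidegree $\mu$ in $(y_1,\ldots,y_J)$. Therefore
\begin{equation}\label{eq:dim}
\dim(V^+/U^+)=\sum_{|\mu|\leq d}\dim\big(V/(U+V_{<|\mu|})\big).
\end{equation}

Let $S$ be a dense family. Applying Lemma~\ref{lem:pattern} $J$ times, we find
for each $i\leq J$ distinct integers $u_{i,0},\ldots,u_{i,d}$, and a dense family
$S^+$ of tuples $(x,y_1,\ldots,y_J)$, such that
\[
x^{(\mu)}:=x+\sum_iu_{i,\mu_i}\iota(y_i)\in S
\qquad\text{for all }\mu\in\{0,\ldots,d\}^J.
\]
By Newton interpolation, a polynomial in $u_1,\ldots,u_J$ of total degree less
than $j$ is determined by its values at the nodes $(u_{i,\mu_i})_i$ with
$|\mu|<j$. So the value of $V^+$ is determined by the values $V(x^{(\mu)})$
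with $|\mu|\leq d$.

Fix the value of $U^+$ and choose the $V(x^{(\mu)})$ in order of increasing
$|\mu|$. When $\mu$ is reached, both $U(x^{(\mu)})$ and $V_{<|\mu|}(x^{(\mu)})$
are already known. Thus
\begin{equation}\label{eq:product}
\nu(V^+|U^+;S^+)\leq\prod_{|\mu|\leq d}\nu(V|U+V_{<|\mu|};S).
\end{equation}

For (i), take $U=0$ and let $S$ be given by Lemma~\ref{lem:basic}(ii) for the
systems $V_{<j}$ with $j<j_0$. Bound the other factors of \eqref{eq:product} by
\eqref{eq:trivial}, compare with \eqref{eq:dim}, and let $\Delta'\to\Delta(V)$.

For (ii), the $\binom{d-1+J}{J}$ factors with $|\mu|\leq d-1$ all equal
$\nu(V|U;S)$. Bounding the others by \eqref{eq:trivial} gives
$\binom{d-1+J}{J}\Delta(V|U)\leq\Delta(V^+|U^+)\leq\Delta(V^+)$.
\end{proof}

\subsection{Polynomial arguments}
From now on $F=(F_1,\ldots,F_R)$ consists of linearly independent integer forms
of degree $d$ in $n$ variables. Let $\cM$ be a finite set of monomials in some
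auxiliary variables, and let $\cM^j$ be the set of products of $j$ of its
elements. We identify $(x_\xi)_{\xi\in\cM}\in\Z^{n\#\cM}$ with the polynomial
vector
\[
X=\sum_{\xi\in\cM}x_\xi\,\xi,\qquad\text{so that}\qquad F(X)\in\spn{\cM^d}^R.
\]
For a subspace $\cK\subset\spn{\cM^d}^R$, let $[\cK]$ be the system of forms
$\lambda(F(X))$, where $\lambda$ runs over the linear functionals that vanish on
$\cK$. It records $F(X)$ modulo $\cK$. We have $[\cK\cap\cK']=[\cK]+[\cK']$,
and $\dim([\cK]/[\cK'])\leq\dim(\cK'/\cK)$ when $\cK\subset\cK'$.

Suppose that $\cN$ is a finite set of monomials and $\psi$ is an integer
polynomial with $\psi\spn\cN\subset\spn\cM$. Then $Y\mapsto\psi Y$, for $Y$
supported on $\cN$, is a direction.

\begin{lemma}\label{lem:degree}
Let $0\leq j\leq d$. If $\lambda(F(X+u\psi Y))$ has degree less than $j$ in $u$
for all $X,Y$, then $\lambda$ vanishes on $(\psi^j\spn{\cN^j\cM^{d-j}})^R$.
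\end{lemma}

\begin{proof}
Write $\lambda=(\lambda_1,\ldots,\lambda_R)$. Take $X=px$ and $Y=p'x$ with
$p\in\spn\cM$, $p'\in\spn\cN$ and $x\in\Q^n$. The coefficient of $u^j$ is
$\binom dj\sum_rF_r(x)\lambda_r(\psi^jp'^jp^{d-j})$. As the $F_r$ are linearly
independent, each $\lambda_r(\psi^jp'^jp^{d-j})$ is zero. Now polarise.
\end{proof}

The rank of $F$ is used only in the next lemma. Put $N_0=R\,\#\cM^{d-1}$ and
define a linear map
\[
\mathcal D_X:\Q^n\to\spn{\cM^{d-1}}^R=\Q^{N_0},\qquad
\mathcal D_X(z):=(z\cdot\nabla F_r(X))_{r\leq R}.
\]

\begin{lemma}\label{lem:tangent}
Assume that $\rk F\geq dN_0$. Let $S$ be a dense family in $\Z^{n\#\cM}$ and
fix $\eta>0$. For large $P$, at least half of the $X\in S$ satisfy
\begin{equation}\label{eq:good}
\#\mathcal D_X(\Z^n\cap[-P,P]^n)\geq P^{dN_0-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
We first construct one point at which the image is large. Let $B$ be a new
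variable and $\widetilde\cM=\cM\cup B\cM$, so that
$R\,\#\widetilde\cM^{d-1}=dN_0$. For a non-zero complex functional
$\lambda=(\lambda_r)$ on $\spn{\widetilde\cM^{d-1}}^R$, consider the cone of
complex $X$ supported on $\widetilde\cM$ with
$\sum_r\lambda_r(\nabla F_r(X))=0$.

Choose $p\in\spn{\widetilde\cM}$ with $(\lambda_r(p^{d-1}))_r\neq0$. The cone
meets the subspace $\{px:x\in\CC^n\}$ in a subset of codimension at least
$\rk F$ in that subspace. Every component of the cone contains $0$, so the cone
itself has codimension at least $\rk F\geq dN_0$. Since $\lambda$ varies in a
projective space of dimension $dN_0-1$, the union of these cones is not Zariski
dense.

Hence there are integral $X_0,X_1$, supported on $\cM$, such that
$\mathcal D_{X_0+BX_1}$ maps $\Q^n$ onto the polynomials in $B$ of degree less
than $d$ with coefficients in $\Q^{N_0}$. Now specialise $B$ to a positive
integer and put $Y=X_0+BX_1$. Expanding in base $B$, we see that
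$\mathcal D_Y(\Z^n\cap[-CB,CB]^n)$ contains $c\cdot\{0,\ldots,B^d-1\}^{N_0}$,
where $c,C\in\N$ do not depend on $B$.

Suppose that the lemma fails. Along a subsequence, the $X\in S$ violating
\eqref{eq:good} then form a dense family $S'$. Fix $w\in\N$, and let $L$ be given
by Lemma~\ref{lem:pattern} for $S'$ and $g=w+d-1$. Choose $B=P^{1-o(1)}$ with
$CB\leq P$ and $L|Y|\leq P$. We obtain a point $X$ and distinct
$u_1,\ldots,u_g\leq L$ with $X+u_jY\in S'$ for all $j$.

Let $Z\subset\Z^n\cap[-P,P]^n$ be a set of size $B^{dN_0}$ on which
$\mathcal D_Y$ is injective. The polynomials
\[
u\mapsto\mathcal D_{X+uY}(z_0+z_1u+\cdots+z_{w-1}u^{w-1}),\qquad z_i\in Z,
\]
are distinct. Indeed, if $i$ is the largest index with $z_i\neq z_i'$, then the
coefficient of $u^{i+d-1}$ in the difference is $\mathcal D_Y(z_i-z_i')\neq0$.

These polynomials have degree less than $g$, so they are determined by their
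values at the $u_j$. At $u_j$ the argument lies in a union of $P^{o(1)}$ integer
translates of $[-P,P]^n$, so there are at most $P^{dN_0-\eta+o(1)}$ possible
values. Thus $wdN_0\leq(w+d-1)(dN_0-\eta)$, which is false for large $w$.
\end{proof}

\subsection{Low orders of vanishing}
For the rest of this section, $\eps$, $d$ and $F$ are as in
Proposition~\ref{prop:key}. We put
\begin{equation}\label{eq:parameters}
\begin{gathered}
h=\left\lfloor\frac{(\log d)^{1/3}}{\log\log d}\right\rfloor,\qquad
M=\left\lceil\Big(6+\frac\eps2\Big)\frac{\log d}{\log\log d}\right\rceil,\qquad
\Theta=\lceil d^{3/h}\rceil,\qquad
D=\left\lfloor\frac d{2\Theta^2}\right\rfloor,\\
J=2h^2,\qquad K=d^{6h},\qquad A=dK,\qquad
H=(d(1+\Theta)A+1)^h,\qquad \Pi=\binom{d+J}J.
\end{gathered}
\end{equation}
As $d$ is large, we have
\begin{equation}\label{eq:sizes}
D\Theta+J\leq d/\Theta,\qquad DK\Theta\leq K(d-1)\leq A,\qquad H\leq(d^2A)^h.
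\end{equation}

The auxiliary variables are $s_1,\ldots,s_h$, $t_1,\ldots,t_M$, and $v_{l,i}$
for $l\leq h$ and $i\leq J$. For $0\leq m\leq M$ and
$\cT\subset\{1,\ldots,h\}$, let $\cM(m,\cT)$ be the set of monomials
$\tau\xi_1\cdots\xi_h$ of the following shape.
\begin{itemize}
\item The factor $\tau$ is one of $1,t_1,\ldots,t_m$. We put
$A_\tau=(1+\Theta)A$ if $\tau=1$, and $A_\tau=A$ otherwise.
\item The factor $\xi_l$ is one of $1,s_l,\ldots,s_l^{A_\tau}$. If $l\in\cT$,
it may instead be one of $v_{l,1},\ldots,v_{l,J}$.
\end{itemize}
For $\cM=\cM(m,\cT)$, at most $H\Pi^{\#\cT}$ monomials of $\cM^d$ have a given
exponent in $t$. Consequently
\[
d\,\#\cM^{d-1}\leq dH\Pi^h(d+1)^M\leq(d+1)^{M+O(h^3)}.
\]
Since $h^3=o(M)$ as $d\to\infty$, Lemma~\ref{lem:tangent} applies to all these
sets.

For $g\in\spn{\cM^d}^R$ let $g_\alpha$ be the coefficient of $t^\alpha$ in $g$.
Fix a non-empty set $\cI$ of exponents $\alpha\in\Z_{\geq0}^M$ with
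$|\alpha|\leq d$. For $\cM=\cM(M,\cT)$, $1\leq l\leq h$ and $1\leq a\leq d$,
define
\[
\cK_{l,a}:=\{g\in\spn{\cM^d}^R:(s_l-a)^{DK\Theta}\mid g_\alpha
\text{ for all }\alpha\in\cI\},\qquad U_{l,a}:=[\cK_{l,a}].
\]
We call the systems $U_{l,a}$ \emph{blocks}. Any sum $U$ of blocks satisfies
\begin{equation}\label{eq:capacity}
d\dim U\leq C(\cT):=dR\,\#\cI\,H\Pi^{\#\cT}.
\end{equation}
We begin with one block for each $l$.

\begin{lemma}\label{lem:oneblock}
For all $\cT$ and $a_1,\ldots,a_h$ we have
$\Delta(U_{1,a_1}+\cdots+U_{h,a_h})\leq hC(\cT)/A$.
\end{lemma}

\begin{proof}
The substitution $s_l\mapsto s_l+a_l$ induces a unimodular change of the
variables $x_\xi$, so we may replace every $a_l$ by $0$. Let $F_{r,\gamma}$ be
the coefficient of $\gamma\in\cM^d$ in $F_r(X)$. Our system is contained in the
span of those $F_{r,\gamma}$ for which the $t$-exponent of $\gamma$ lies in
$\cI$ and some $s_l$ has exponent less than $A$.

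Let $\Gamma$ be the set of such $\gamma$ that are divisible by $s_1\cdots s_h$.
The other $\gamma$ number at most $h\,\#\cI\,H\Pi^{\#\cT}/A$. By
Lemma~\ref{lem:basic}, it suffices to show that
$V=\spn{F_{r,\gamma}:r\leq R,\ \gamma\in\Gamma}$ has deficiency zero.

If a monomial has $s$-exponent $(i_1,\ldots,i_h)$, call $(\min\{i_l,A\})_l$ its
\emph{class}. Order the classes coordinatewise. Let $\beta$ be the class of an
element of $\Gamma$, and let $\Gamma_\beta$ and $\cM_\beta$ be the sets of
elements of $\Gamma$ and $\cM$ of class $\beta$. We need two facts about
$\gamma\in\Gamma_\beta$.

First, every divisor of $\gamma$ has class at most $\beta$, and no product of two
elements of $\cM_\beta$ divides $\gamma$, because $1\leq\beta_l<A$ for some $l$.
So $F_{r,\gamma}$ is an affine function of the variables
$(x_\xi)_{\xi\in\cM_\beta}$, with coefficients depending only on variables of
smaller class. At a point $X$, the linear parts of these functions form the map
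\[
\mathcal L_X:(z_\xi)_{\xi\in\cM_\beta}\mapsto
\pi\big((\mathcal D_X(z_\xi))_{\xi\in\cM_\beta}\big).
\]
Here $\pi$ sends a tuple $(g^{(\xi)})$ of elements of $\spn{\cM^{d-1}}^R$ to the
coefficients of $\sum_\xi\xi g^{(\xi)}$ at $\Gamma_\beta$.

Second, $\gamma\in\cM_\beta\cM^{d-1}$, so that $\pi$ is onto
$\Q^{R\#\Gamma_\beta}$. To see this, write $\gamma$ as a product of $d$ elements
of $\cM$ and mark one factor for which $A_\tau$ is largest. Treat each $l$ in
turn. If the marked factor contains some $v_{l,i}$, exchange it for the power of
$s_l$ in another factor; there is one since $s_l\mid\gamma$. Then move powers of
$s_l$ into the marked factor until its exponent is $A_\tau$ or none remain
elsewhere. At the end, the marked factor has class $\beta$.

Now let $S$ be a dense family and $\eta>0$. Let $S'$ be the set of $X\in S$
satisfying \eqref{eq:good}, which is dense by Lemma~\ref{lem:tangent}. Put
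$n_\beta=\#\cM_\beta$. A fibre of $\pi$ contains at most
$P^{d(n_\beta N_0-R\#\Gamma_\beta)+o(1)}$ integer points of size $P^{d+o(1)}$.
Hence, for $X\in S'$, the map $\mathcal L_X$ takes at least
$P^{dR\#\Gamma_\beta-n_\beta\eta-o(1)}$ values on integer points of size at most
$P$.

Add to the points of one fibre of $\mathcal L_X$ a chosen preimage of each of
these values. By linearity, the sums are distinct. So every fibre of
$\mathcal L_X$ contains at most
\[
P^{nn_\beta-dR\#\Gamma_\beta+n_\beta\eta+o(1)}
\]
integer points of size $P^{1+o(1)}$.

To count the $X\in S'$ with a given value of $V$, choose the variables class by
class, in an order refining the partial order. Keep only those partial choices
that extend to a point of $S'$. Use the last bound for the classes that occur in
$\Gamma$, and the trivial bound for the others. We find at most
$P^{n\#\cM-dR\#\Gamma+\eta\#\cM+o(1)}$ points. Thus
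$\#V(S)\geq P^{dR\#\Gamma-\eta\#\cM-o(1)}$. Since $\dim V\leq R\#\Gamma$ and
$\eta$ is arbitrary, $\Delta(V)=0$.
\end{proof}

We now pass to all the blocks, one value of $l$ at a time.

\begin{lemma}\label{lem:thin}
For $\cT=\emptyset$ we have
\[
\Delta\Bigg(\sum_{l=1}^h\sum_{a=1}^dU_{l,a}\Bigg)\leq d^{-2}RA^h\,\#\cI.
\]
\end{lemma}

\begin{proof}
For $0\leq i\leq h$, say that a system has \emph{level} $i$ if it has the shape
\[
U=\sum_{l\leq i}U_{l,a_l}+\sum_{l>i}\sum_{a=1}^dU_{l,a},
\]
formed with $\cM=\cM(M,\cT)$ for some $\cT\subset\{1,\ldots,i\}$. Let $\eta_i$
be the maximum of $\Delta(U)/C(\cT)$ over the systems of level $i$. By
Lemma~\ref{lem:oneblock}, $\eta_h\leq h/A\leq d^{-6h}$. We claim that
\begin{equation}\label{eq:recursion}
\eta_i\leq2d(\eta_{i+1}+d^{-6h})\qquad(0\leq i<h).
\end{equation}
This gives $\eta_0\leq3(2d)^hd^{-6h}$. The lemma then follows from
$H\leq(d^2A)^h$, since $3\cdot2^hd^{-3h}\leq d^{-3}$.

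Let $U$ have level $i$ and put $l=i+1$. Let $U^{(a)}=[\cK^{(a)}]$ be obtained
from $U$ by omitting the blocks $U_{l,a'}$ with $a'>a$, where $\cK^{(a)}$ is the
intersection of the subspaces defining the remaining blocks. Then $U^{(1)}$ has
level $i+1$ and $U^{(d)}=U$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:chain}
\Delta(U)\leq\eta_{i+1}C(\cT)+\sum_{a=2}^d\Delta(U^{(a)}|U^{(a-1)}).
\end{equation}

Fix $a\geq2$ and put $V=U^{(a)}$. Let $\cN$ be the set of monomials of $\cM$
that do not involve $s_l$. We use the direction $Y\mapsto\psi Y$, where
\[
\psi=\prod_{1\leq a'\leq d,\ a'\neq a}(s_l-a')^K.
\]
This is allowed because $\deg\psi\leq A$.

Let us check that $V_{<d-1}\subset U^{(a-1)}$. Let $\lambda$ vanish on
$\cK^{(a)}$, and suppose that $\lambda(F(X))\in V_{<d-1}$. Given
$g\in\cK^{(a-1)}$, let $g'$ be the unique polynomial vector of degree less than
$DK\Theta$ in $s_l$ with
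\[
\psi^{d-1}g'\equiv g\pmod{(s_l-a)^{DK\Theta}}.
\]
Deleting $s_l$ from a monomial of $\cM$ gives one of $\cN$, and
$DK\Theta\leq A$. So $g'\in\spn{\cN^{d-1}\cM}^R$, and Lemma~\ref{lem:degree}
gives $\lambda(\psi^{d-1}g')=0$.

Moreover $g-\psi^{d-1}g'\in\cK^{(a)}$. The condition at $s_l=a$ holds by
construction. The conditions at $s_l=a'<a$ hold because $K(d-1)\geq DK\Theta$.
The conditions on the other $s_{l'}$ hold because $g\mapsto g'$ is linear over
the polynomials in the variables other than $s_l$. Hence $\lambda(g)=0$, as
required.

Lemma~\ref{lem:growth}(ii) now applies. Since $J\leq d$, we have
$\binom{d-1+J}J\geq\Pi/2$, and so
\begin{equation}\label{eq:oneterm}
\Delta(U^{(a)}|U^{(a-1)})\leq2\Delta(V^+)/\Pi.
\end{equation}

It remains to bound $\Delta(V^+)$. Its variables are the coefficients of
$X^+=X+\sum_jv_{l,j}Y_j$, which is the general vector supported on
$\cM(M,\cT\cup\{l\})$. The coefficient of $u^\mu$ in $F(X+\psi\sum_ju_jY_j)$ is
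$\psi^{|\mu|}$ times the coefficient of $\prod_jv_{l,j}^{\mu_j}$ in $F(X^+)$. So
the operation $+$ sends each block into the corresponding block for
$\cT\cup\{l\}$.

For $a'\neq a$, the polynomial $\psi^{|\mu|}$ is divisible by
$(s_l-a')^{DK\Theta}$ as soon as $|\mu|\geq D\Theta$. So only the $\mu$ with
$|\mu|<D\Theta$ contribute to $U_{l,a'}^+$. By \eqref{eq:sizes}, their number is
\[
\binom{D\Theta-1+J}J\leq\Big(\frac{D\Theta+J}d\Big)^J\Pi
\leq\Theta^{-J}\Pi\leq d^{-6h}\Pi.
\]
Thus $V^+$ is contained in the sum of a system of level $i+1$, formed with
$\cT\cup\{l\}$, and a system of dimension at most $d^{-6h}\Pi\dim U$. By
Lemma~\ref{lem:basic} and \eqref{eq:capacity},
\[
\Delta(V^+)\leq\Pi\,C(\cT)(\eta_{i+1}+d^{-6h}).
\]
Together with \eqref{eq:chain} and \eqref{eq:oneterm}, this proves
\eqref{eq:recursion}.
\end{proof}

\subsection{Averaging over the order of vanishing}
Let
\[
\phi:=\prod_{l=1}^h\prod_{a=1}^d(s_l-a)^{K\Theta},
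\]
which has degree $\Theta A$ in each $s_l$. Let $0\leq m\leq M$ and
$\cM=\cM(m,\emptyset)$. For $g\in\spn{\cM^d}^R$, the entries of $g_\alpha$ are
arbitrary polynomials of degree at most $dA+(d-|\alpha|)\Theta A$ in each $s_l$.

Let $\kappa=(\kappa_\alpha)$ be a collection of integers indexed by the
$\alpha\in\Z_{\geq0}^m$ with $|\alpha|\leq d$, and satisfying
$0\leq\kappa_\alpha\leq d-|\alpha|$. Define
\[
V_m(\kappa):=\big[\{g\in\spn{\cM^d}^R:\phi^{\kappa_\alpha}\mid g_\alpha
\text{ for all }\alpha\}\big].
\]
Raising $\kappa_\alpha$ from $j-1$ to $j$ increases $d\dim V_m(\kappa)$ by at
most $c(d-|\alpha|-j)$, where
\[
c(i):=dR\big((dA+(i+1)\Theta A+1)^h-(dA+i\Theta A+1)^h\big)\geq dRA^h.
\]
Put $\ell=\lfloor h/\log h\rfloor$, which is less than $D$, and for $j\geq1$
define
\[
w_m(j):=d^{-3}+(\ell+1)^{m-M}\binom{j-1}\ell\binom D\ell^{-1}.
\]
The identity
$\sum_{i=1}^j\binom{i-1}\ell=\binom j{\ell+1}=\frac j{\ell+1}\binom{j-1}\ell$
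gives
\begin{equation}\label{eq:mean}
\sum_{i=1}^jw_{m+1}(i)=j\,w_m(j).
\end{equation}

\begin{lemma}\label{lem:average}
For all $m$ and $\kappa$ we have
\[
\Delta(V_m(\kappa))\leq\Phi_m(\kappa):=
\sum_\alpha\sum_{j=1}^{\kappa_\alpha}w_m(j)\,c(d-|\alpha|-j).
\]
\end{lemma}

\begin{proof}
Write $\kappa\wedge j$ for $(\min\{\kappa_\alpha,j\})_\alpha$. The case
$\kappa=0$ is trivial. We argue by downward induction on $m$.

Let $m=M$ and $\cI=\{\alpha:\kappa_\alpha\geq1\}$. The system
$V_M(\kappa\wedge D)$ is contained in the system of Lemma~\ref{lem:thin}. So its
deficiency is at most $d^{-2}RA^h\#\cI$, which does not exceed the contribution
of $j=1$ to $\Phi_M(\kappa)$. As $w_M(j)\geq1$ for $j>D$, the bound for
$V_M(\kappa)$ follows from Lemma~\ref{lem:basic}(iii).

Let $m<M$. We use a second induction, on $j_0=\max_\alpha\kappa_\alpha$. Put
$V=V_m(\kappa)$. Let $\cN$ be the set of monomials in $s_1,\ldots,s_h$ with all
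exponents at most $A$. We apply Lemma~\ref{lem:growth}(i) with the direction
$Y\mapsto\phi Y$ and a single parameter $u$.

If $j<\kappa_\alpha$, then $(\phi^j\spn{\cN^j\cM^{d-j}})^R$ contains every
element of $\spn{\cM^d}^R$ of the shape $t^\alpha\phi^jp(s)$, by a comparison of
degrees. So Lemma~\ref{lem:degree} gives $V_{<j}\subset V_m(\kappa\wedge j)$. By
the second induction,
\[
\sum_{0\leq j<j_0}\Delta(V_{<j})\leq\sum_{0\leq j<j_0}\Phi_m(\kappa\wedge j)
=\sum_\alpha\sum_{j=1}^{\kappa_\alpha}(j_0-j)\,w_m(j)\,c(d-|\alpha|-j).
\]

Next, the coefficient of $t^\alpha u^i$ in $F(X+u\phi Y)$ is $\phi^i$ times the
coefficient of $t^\alpha t_{m+1}^i$ in $F(X+t_{m+1}Y)$. Hence
$V^+\subset V_{m+1}(\kappa^+)$, where
$\kappa^+_{(\alpha,i)}=\max\{\kappa_\alpha-i,0\}$. By the first induction and
\eqref{eq:mean},
\[
\Delta(V^+)\leq\sum_\alpha\sum_{\substack{i\geq0,\ j'\geq1\\ i+j'\leq\kappa_\alpha}}
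w_{m+1}(j')\,c(d-|\alpha|-i-j')
=\sum_\alpha\sum_{j=1}^{\kappa_\alpha}j\,w_m(j)\,c(d-|\alpha|-j).
\]
Adding the two bounds gives $j_0\Delta(V)\leq j_0\Phi_m(\kappa)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Let $V$ be spanned by all the coefficients of $F(X)$ for
$\cM=\cM(0,\emptyset)$. Applying Lemma~\ref{lem:curve} $h$ times, with
$w=(1+\Theta)A$, gives
\[
H\,\Delta(\spn{F_1,\ldots,F_R})\leq\Delta(V).
\]
The subsystem $V_0(d)$ has codimension at most
$R(dA+1)^h\leq RH\Theta^{-h}\leq RHd^{-3}$ in $V$. Also
$\sum_{j=1}^dc(d-j)\leq dRH$. Lemmas~\ref{lem:basic} and~\ref{lem:average}
therefore yield
\[
\Delta(\spn{F_1,\ldots,F_R})\leq
dR\left(2d^{-3}+(\ell+1)^{-M}\binom d\ell\binom D\ell^{-1}\right).
\]
Now let $d\to\infty$. Since $\ell=o(h)$, we have
$\binom d\ell\binom D\ell^{-1}\leq(3\Theta^2)^\ell=d^{o(1)}$. Since
$\log(\ell+1)\sim\frac13\log\log d$, we have
$(\ell+1)^{-M}=d^{-2-\eps/6+o(1)}$. So the bracket is $o(d^{-2})$, which proves
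the proposition. \qed

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:limit} and~\ref{thm:L1}}

From now on $f$ is as in Theorem~\ref{thm:main}. In particular $n\geq6d$. The
letters in \eqref{eq:parameters} are no longer reserved. Implied constants
depend on $f$ and $\cB$.

\subsection{The local densities}
Birch's estimates for these need exponentially many variables, so we give direct
proofs. Put $I(\gamma)=\int_\cB\ee(\gamma f(x))\dd x$.

\begin{lemma}\label{lem:local}
For $\gcd(a,q)=1$ we have $S_{a,q}\ll q^{n-3}$. The density $\fJ$ exists and has
bounded variation, and $I(\gamma)\ll(1+|\gamma|)^{-1}$.
\end{lemma}

\begin{proof}
By the Nullstellensatz there is a $D_f\in\N$ such that the ideal of
$\Z[x_1,\ldots,x_n]$ generated by the partial derivatives of $f$ contains $D_f$
times a power of each variable. Put $\nu=v_p(D_f)$. Then
$p^{\nu+1}\nmid\nabla f(x)$ for primitive $x\in\Z_p^n$.

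Let $p\nmid a$ and $r\geq2\nu+2$. Replacing $x$ by $x+p^{r-\nu-1}y$ and averaging
over $y$ shows that the integral of $\ee(af(x)/p^r)$ over the primitive
$x\in\Z_p^n$ vanishes. By homogeneity, the vectors of valuation $j$ contribute
nothing to $p^{-rn}S_{a,p^r}=\int_{\Z_p^n}\ee(af(x)/p^r)\dd x$ whenever
$r-jd\geq2\nu+2$. Hence, for every $r\geq1$,
\[
p^{-rn}|S_{a,p^r}|\leq p^{-n(r-2\nu-1)/d}.
\]
This is $O_p(p^{-3r})$, and it is at most $p^{-3r}$ if $p\nmid D_f$ and
$r\geq2$. For $p\nmid dD_f$, Deligne's theorem
\cite[Th\'eor\`eme 8.4]{Deligne} gives $|S_{a,p}|\leq(d-1)^np^{n/2}$, which is at
most $p^{n-3}$ for large $p$. The first claim follows by multiplicativity.

The vector field $v=\nabla f/\|\nabla f\|_2^2$ is smooth away from $0$ and
homogeneous of degree $1-d$. For $\chi\in C_c^1(\R)$ we have
$\chi'(f)=v\cdot\nabla(\chi\circ f)$. Apply the divergence theorem to $\cB$ with
a small cube around $0$ removed, and let the cube shrink. Since $n>d$, we obtain
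\[
\left|\int_\cB\chi'(f(x))\dd x\right|\leq\sup|\chi|
\left(\int_{\partial\cB}\|v\|_2+\int_\cB|\operatorname{div}v|\right)
\ll\sup|\chi|.
\]
So the distributional derivative of the image measure is a finite measure. This
gives the assertion on $\fJ$, and the bound for $I$ follows by partial
integration.
\end{proof}

Write $S(\alpha)=\sum_{x\in\Z^n\cap P\cB}\ee(\alpha f(x))$. Splitting into
residue classes and comparing sums with integrals gives, for $q\leq P$,
\begin{equation}\label{eq:major}
S(a/q+\beta)=P^nq^{-n}S_{a,q}I(P^d\beta)+O\big(qP^{n-1}(1+P^d|\beta|)\big).
\end{equation}
Let $\fM(Q)\subset\R/\Z$ be the set of $\alpha$ within $QP^{-d}$ of a rational
number with denominator at most $Q$. We choose a prime $T\asymp P^{1/100}$ and
put
\[
Q=T^2,\qquad T_0=\lfloor T^{1/2}\rfloor,\qquad Y=T\lceil P/T^2\rceil\asymp P/T.
\]

\subsection{The minor arc part of a bounded function}
In this subsection $k:\Z\to\CC$ is supported on $[-bP^d,bP^d]$ and satisfies
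$|k|\leq1$. All estimates are uniform in $k$. Put
$\widehat k(\alpha)=\sum_mk(m)\ee(-\alpha m)$, and write $k=k^\sharp+k^\flat$ with
\[
k^\sharp(m)=\int_{\fM(Q)}\widehat k(\alpha)\ee(\alpha m)\dd\alpha.
\]

\begin{lemma}\label{lem:moment}
We have $\sum_{x\in\Z^n\cap P\cB}|k^\flat(f(x))|^2\ll P^n\log P$.
\end{lemma}

\begin{proof}
It suffices to treat $k^\sharp$. Expand the square, and use
$2|\widehat k(\alpha)\widehat k(\alpha')|\leq
|\widehat k(\alpha)|^2+|\widehat k(\alpha')|^2$ together with
$\fM(Q)-\fM(Q)\subset\fM(Q^2)$. By Parseval's identity, the sum is
$\ll P^d\int_{\fM(Q^2)}|S(\alpha)|\dd\alpha$. By \eqref{eq:major} and
Lemma~\ref{lem:local}, this is $\ll P^n\log P+Q^{10}P^{n-1}$.
\end{proof}

For $c=(c_0,\ldots,c_d)\in\Z^{d+1}$ define
\[
L_u(c):=\sum_{j=0}^dc_jT^{d-j}u^j,\qquad
\Psi(c):=\frac1{T_0}\sum_{u=1}^{T_0}k^\flat(L_u(c)).
\]

\begin{lemma}\label{lem:variance}
If $Z\asymp Y^d$ and $P$ is large, then
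$\sum_{|c|\leq Z}|\Psi(c)|^2\ll Z^{d+1}/T_0$.
\end{lemma}

\begin{proof}
Let $w(y)=\big(\sin(\pi y/2Z)/(\pi y/2Z)\big)^2$. Then $w\gg1$ on $[-Z,Z]$, and
$\sum_{y\in\Z}w(y)\ee(\theta y)=0$ when the distance $\|\theta\|$ from $\theta$
to $\Z$ is at least $1/(2Z)$. We insert the weight $\prod_jw(c_j)$, extend the
sum to all $c$, and expand the square.

Consider the term indexed by $u\neq u'$. It is an integral over
$\alpha,\alpha'\notin\fM(Q)$, whose integrand vanishes unless
\[
\theta_j:=T^{d-j}(\alpha u^j-\alpha'u'^j)
\]
satisfies $\|\theta_j\|<1/(2Z)$ for all $j$. Suppose that this holds. Regard
$\alpha$ and $\alpha'$ as real numbers and put $\alpha_1=\alpha T(u-u')$. For
$0\leq j<d$, the number
\[
T\theta_{j+1}-u'\theta_j=\alpha_1T^{d-1-j}u^j
\]
lies within $T/Z$ of an integer $m_j$. For $j<d-1$ we get
$|um_j-Tm_{j+1}|\leq2T^2/Z<1$, so $um_j=Tm_{j+1}$. As $\gcd(u,T)=1$, it follows
that $T^{d-1}\mid m_0$. Thus $\|\alpha_1\|\leq T^{2-d}/Z\ll T^2P^{-d}$.

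So $\alpha$ is within $O(TP^{-d})$ of a fraction with denominator
$T|u-u'|\leq Q$. This contradicts $\alpha\notin\fM(Q)$. Hence all the terms with
$u\neq u'$ vanish.

For $u=u'$, note that the equation $L_u(c)=m$ successively fixes
$c_d,\ldots,c_1$ modulo $T$, and then fixes $c_0$. Its solutions therefore have
total weight $O((Z/T)^d)$. Since $\sum_m|k^\flat(m)|^2\ll P^d\ll ZT^d$, each of
the $T_0$ diagonal terms is $O(Z^{d+1}/T_0^2)$.
\end{proof}

\begin{lemma}\label{lem:minor}
There is $\delta=\delta(f)>0$ such that
$\sum_{x\in\Z^n\cap P\cB}k^\flat(f(x))\ll P^{n-\delta}$.
\end{lemma}

\begin{proof}
Write $f(x+sy)=\sum_{j=0}^dF_j(x,y)s^j$ and $F=(F_0,\ldots,F_d)$, so that
$f(Tx+uy)=L_u(F(x,y))$.

We claim that $\rk F\geq n$. Given $\lambda\neq0$, choose $\tau$ with
$\sum_j\lambda_j\binom dj\tau^j\neq0$. On the subspace $y=\tau x$, the form
$\sum_j\lambda_jF_j$ is a non-zero multiple of $f(x)$. So its cone of critical
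points meets this $n$-dimensional subspace only at $0$, and the claim follows.
By \eqref{eq:n}, Proposition~\ref{prop:key} applies with $\eps/2$ and $R=d+1$.
It gives $\Delta(\spn{F_0,\ldots,F_d})\leq1/1000$.

Let $\mathcal C=\Z^{2n}\cap[-2Y,2Y]^{2n}$. There is a $\delta_1\in(0,1/1000)$
such that, for all large $Y$ and all $\mathcal E\subset\mathcal C$,
\begin{equation}\label{eq:robust}
\#\mathcal E\geq Y^{2n-\delta_1}\quad\Longrightarrow\quad
\#F(\mathcal E)\geq Y^{d(d+1)-1/500}.
\end{equation}
Otherwise, counterexamples with $\delta_1\to0$ and $Y\to\infty$ would form a
dense family showing that the deficiency is at least $1/500$.

Let $\mathcal E_1$ be the set of $(x,y)\in\mathcal C$ with
$|\Psi(F(x,y))|>T_0^{-1/4}$. By Lemma~\ref{lem:variance},
\[
\#F(\mathcal E_1)\ll Y^{d(d+1)}T_0^{-1/2}\ll Y^{d(d+1)-1/400}.
\]
So \eqref{eq:robust} shows that $\#\mathcal E_1<Y^{2n-\delta_1}$.

For $1\leq u\leq T_0$, every point of $\Z^n$ has exactly $(Y/T)^n$
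representations as $Tx+uy$ with $x\in\Z^n$ and $y\in\{1,\ldots,Y\}^n$. The sum
in the lemma therefore equals
\[
\Big(\frac TY\Big)^n\sum_{x,y}\frac1{T_0}
\sum_{\substack{1\leq u\leq T_0\\ Tx+uy\in P\cB}}k^\flat(f(Tx+uy)),
\]
and only pairs $(x,y)\in\mathcal C$ contribute. Let $\mathcal E_2$ be the set of
pairs for which $Tx+uy\in P\cB$ holds for some but not all $u$. For these, $Tx$
is within $T_0Y$ of the boundary of $P\cB$. So
$\#\mathcal E_2\ll Y^{2n}T_0/T\ll Y^{2n-\delta_1}$.

Outside $\mathcal E=\mathcal E_1\cup\mathcal E_2$, the average over $u$ is either
$0$ or $\Psi(F(x,y))$. These pairs contribute $O(P^nT_0^{-1/4})$. By the
Cauchy--Schwarz inequality and Lemma~\ref{lem:moment}, the pairs in $\mathcal E$
contribute
\[
\ll\big((T/Y)^n\#\mathcal E\big)^{1/2}(P^n\log P)^{1/2}\ll P^{n-\delta_1/3}.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:L1}}
Only the integers with $|m|\leq bP^d$ contribute. Put
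\[
r^\sharp(m)=\int_{\fM(Q)}S(\alpha)\ee(-\alpha m)\dd\alpha.
\]
The sum in Lemma~\ref{lem:minor} equals $\sum_mk(m)(r_P(m)-r^\sharp(m))$.
Choosing $k$ so that every term is non-negative, we get
\[
\sum_{|m|\leq bP^d}|r_P(m)-r^\sharp(m)|\ll P^{n-\delta}.
\]

Let $\fJ_Q(y)=\int_{-Q}^QI(\gamma)\ee(-\gamma y)\dd\gamma$. By
Lemma~\ref{lem:local}, $\fJ_Q\ll\log P$, and truncating $\fS(m)$ at $q\leq Q$
changes it by $O(1/Q)$. The arcs around distinct fractions are disjoint, so
\eqref{eq:major} gives
\[
r^\sharp(m)=P^{n-d}\big(\fS(m)\fJ_Q(mP^{-d})+O(Q^{-1}\log P+Q^5P^{-1})\big).
\]

By Plancherel's theorem, $\|\fJ_Q-\fJ\|_{L^2(\R)}\ll Q^{-1/2}$. On a bounded
interval, $\fJ_Q-\fJ$ has variation $O(Q)$. Comparing the sum with an integral
and using the Cauchy--Schwarz inequality, we obtain
\[
\sum_{|m|\leq bP^d}|\fJ_Q(mP^{-d})-\fJ(mP^{-d})|\ll P^dQ^{-1/2}+Q.
\]
Since $\fS$ is bounded, the theorem follows. \qed

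\subsection{Proof of Theorem~\ref{thm:main}}
As in \cite{DS}, we replace $\fS$ by a periodic function. Put
\[
\fS_q(m):=q^{1-n}\#\{x\in(\Z/q\Z)^n:f(x)\equiv m\bmod q\}.
\]
By orthogonality, this is the part of the series $\fS(m)$ in which the modulus
divides $q$. So $\fS(m)-\fS_q(m)\ll\widetilde\eps(q)$ by Lemma~\ref{lem:local}.
By Theorem~\ref{thm:L1}, the left-hand side in Theorem~\ref{thm:main} equals
\[
P^{-d}\sum_{a\bmod q}\fS_q(a)\sum_{\substack{m\geq1\\ m\equiv a\bmod q}}
k(m)\fJ(mP^{-d})
+O\big(P^{-\delta}\|k\|_\infty+P^{-d}\widetilde\eps(q)\|k\|_1\big).
\]
The function $\fJ$ has bounded variation and vanishes outside $[-b/2,b/2]$. By
partial summation, the inner sum is
\[
\rho(a,q)\int_1^\infty\omega(y)\fJ(yP^{-d})\dd y+O(E(bP^d,q)),
\]
and the integral equals $P^d\Omega(P)$. Finally,
$\sum_a\fS_q(a)\rho(a,q)=\sigma(q)$, while $\fS_q\geq0$ and $\sum_a\fS_q(a)=q$.
\qed

\subsection{Proof of Theorem~\ref{thm:limit}}
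Let $\mathcal R(P)$ be the expression under the limit on the left.
Theorem~\ref{thm:main} and the three hypotheses give a constant $C$ with
\[
\limsup_{P\to\infty}|\mathcal R(P)-\sigma(q)|\leq C\widetilde\eps(q)
\]
for every fixed $q$. Hence
$|\sigma(q)-\sigma(q')|\leq C(\widetilde\eps(q)+\widetilde\eps(q'))$. Since
$\widetilde\eps(z!)\leq1/z$, the sequence $\sigma(z!)$ converges, and
$\mathcal R(P)$ has the same limit. \qed

\section{Applications}\label{s:appl}

In both applications we take $\omega=1$, so that
$\Omega(P)\to\vol\{x\in\cB:f(x)>0\}$. If this volume is zero, then $f\leq0$ on
$\cB$ and the sum over $f(x)>0$ is empty. So we may assume that it is positive.

\subsection{The proof of Theorem~\ref{thm:primes}}
Take $\rho(a,q)=1/\varphi(q)$ if $\gcd(a,q)=1$, and $\rho(a,q)=0$ otherwise. The
prime number theorem in arithmetic progressions verifies the hypotheses of
Theorem~\ref{thm:limit}. By the Chinese remainder theorem,
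\[
\sigma(q)=\prod_{p\mid q}\frac{1-N_pp^{-n}}{1-p^{-1}},
\]
and the result follows on taking $q=z!$. \qed

\subsection{The proof of Theorem~\ref{thm:chowla}}
Take $\rho=0$. For the M\"obius function, the hypotheses of
Theorem~\ref{thm:limit} again follow from the prime number theorem in arithmetic
progressions.

For Hecke eigenvalues we use Deligne's bound $|k(m)|\leq\tau(m)$
\cite{Deligne}, where $\tau$ is the divisor function, and the classical
estimates
\[
\sum_{m\leq x}|k(m)|^2\ll x,\qquad
\sup_{\alpha\in\R}\Bigg|\sum_{m\leq x}k(m)\ee(\alpha m)\Bigg|\ll x^{1/2}\log2x
\]
from \cite[Chapter 5]{Iwaniec}. The first gives $\|k\|_1\ll P^d$. The second
gives $E(x,q)\ll x^{1/2}\log2x$, on detecting the congruence by additive
characters.

In each case, apply Theorem~\ref{thm:limit} to $f$ and to $-f$. \qed

\end{document}
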